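\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\pf{\noindent{\it Proof:}~}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[A criterion for short-time existence of the Ricci flow]{A necessary and sufficient condition for short-time existence of the Ricci flow with small curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the complete metrics from which the Ricci flow starts with small scale-invariant curvature. There is a complete flow with $|Rm|\leq \epsilon/t$ and a Carleson-type bound for $t|Rc|^2$ if and only if, at every point and every small scale, the initial metric is $\epsilon$-close in the mean to the Euclidean metric in some immersed chart. Each implication loses only a dimensional factor in $\epsilon$. Nothing is assumed about the curvature of the initial metric, and the manifold may be arbitrarily collapsed. When the scalar curvature is bounded below, the Carleson bound is automatic, and we obtain a characterization of the conclusion of Perelman's pseudolocality theorem. As a corollary, we get an almost flat manifold theorem with no curvature hypothesis.
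\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Hamilton \cite{H82} proposed to deform a Riemannian metric $g_0$ on a manifold $M^n$ by the equation
\begin{equation}\label{1.1}
\frac{\partial}{\partial t}g=-2Rc(g),\qquad g(0)=g_0,
\end{equation}
and solved it for a short time when $M$ is closed. On a noncompact manifold a hypothesis is needed, since some complete metrics start no complete solution \cite{NE}. Shi \cite{Shi} proved that bounded curvature is enough. Using Yang's local Ricci flow \cite{Yang}, Xu \cite{Xu} replaced the pointwise bound by a bound on local averages of $|Rm|^{p}$, $p>\frac n2$, together with an averaged Sobolev inequality. Both theorems allow $M$ to be collapsed.

Many other sufficient conditions are now known. One can assume that the curvature is locally small in $L^{n/2}$ and that a Sobolev inequality holds \cite{CCL, CHL, Martens, LL}. One can assume an almost Euclidean isoperimetric inequality and a lower bound on scalar curvature, as in Perelman's pseudolocality theorem \cite{P, He}. One can also assume that $g_0$ is $L^\infty$-close to a metric of bounded curvature \cite{Simon, KL}, or bi-Lipschitz to one with gradient locally small in $L^n$ \cite{CL}. These hypotheses look quite different, yet they all lead to an estimate $|Rm|\leq\delta/t$ with $\delta$ small. This raises the question of which property of $g_0$ is responsible for such an estimate.

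In this paper we answer it by a condition which is both necessary and sufficient. Manifolds are connected, without boundary, and of dimension $n\geq2$. Let $B_r\subset\R^n$ be the ball of radius $r$ about $0$. For a positive definite matrix $h$ put
\[
[h]=|h-I|+|h^{-1}-I|.
\]

\begin{definition}\label{def 1.1}
The \emph{oscillation} of $(M,g)$ up to the scale $r_0$ is
\[
\cO(g,r_0)=\sup_{x\in M}\ \sup_{0<r\leq r_0}\ \inf_{\Phi}\Big(\fint_{B_r}[\Phi^*g]^{10n}\,dy\Big)^{\frac1{10n}},
\]
where $\Phi$ runs over the smooth immersions $B_r\to M$ with $\Phi(0)=x$.
\end{definition}

No derivative of $g$ appears here. The charts at different points and scales need not be related in any way. They need not be injective, so small oscillation does not prevent collapse.

Write $\Box=\partial_t-\Delta_{g(t)}$.

\begin{definition}\label{def 1.2}
A smooth Ricci flow on $M\times[0,T]$ is \emph{$\delta$-regular} if there is a smooth function $\theta$ on $M\times(0,T]$ such that
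\begin{equation}\label{1.2}
t|Rm|\leq\delta,\qquad 0\leq\theta\leq\delta^2,\qquad \Box\theta\geq t|Rc|^2 .
\end{equation}
\end{definition}

For a complete flow with heat kernel $K$, the existence of $\theta$ amounts to the Carleson-type bound $\int_0^t\int_M K(x,t;y,s)\,s|Rc|^2\,dV_s\,ds\leq\delta^2$ for all $(x,t)$. Thus (\ref{1.2}) is an intrinsic counterpart of the norms of Koch--Tataru \cite{KT} and Koch--Lamm \cite{KL}. We prove

\begin{theorem}\label{thm 1.3}
There are positive constants $\epsilon_0(n)$ and $C(n)$ with the following property. Let $(M^n,g_0)$ be a complete Riemannian manifold, $r_0>0$ and $0<\epsilon\leq\epsilon_0$.

{\rm (i)} If $\cO(g_0,r_0)\leq\epsilon$, then (\ref{1.1}) has a complete $C\epsilon$-regular solution on $[0,r_0^2]$. For every integer $m\geq0$ it satisfies
\begin{equation}\label{1.3}
\sup_M|\nabla^mRm|\leq \frac{C(m,n)\,\epsilon}{t^{1+\frac m2}},\qquad 0<t\leq r_0^2 .
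\end{equation}

{\rm (ii)} If (\ref{1.1}) has a complete $\epsilon$-regular solution on $[0,r_0^2]$, then $\cO(g_0,r_0)\leq C\epsilon$.
\end{theorem}

So, up to the factor $C(n)$, no condition weaker than small oscillation can produce a regular flow. For instance, the flows of Shi and Xu satisfy $|Rm|\leq Ct^{-a}$ near $t=0$ with $a<1$. They are $Cr^{2-2a}$-regular on $[0,r^2]$, so by (ii) their initial metrics have $\cO(g_0,r)\leq Cr^{2-2a}$. The class is much larger than these. It contains every complete metric $e^{2f}h$ on $\R^n$, or on a quotient of $\R^n$, with $|h-I|$ small in $L^\infty$ and $f$ small in $BMO$; one uses affine charts and the John--Nirenberg inequality.

With a lower bound on the scalar curvature $R$, the function $\theta$ can be dropped from the statement.

\begin{cor}\label{cor 1.4}
Let $(M^n,g_0)$ be complete with $R(g_0)\geq-K$, where $K\geq 0$. If (\ref{1.1}) has a complete solution with $t|Rm|\leq\delta$ on $(0,r_0^2]$, and $\delta+Kr_0^2\leq c(n)$, then
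\[
\cO(g_0,r_0)\leq C(n)\sqrt{\delta+Kr_0^2}.
\]
Moreover, (\ref{1.1}) has a complete solution with $\lim_{t\to0}\sup_M t|Rm|=0$ if and only if $\lim_{r\to0}\cO(g_0,r)=0$.
\end{cor}

Because collapse is allowed, the theorem also carries the theory of collapse with bounded curvature over to metrics with no curvature bound. Let $\lambda_1(g)$ be the first nonzero eigenvalue of the Laplacian.

\begin{cor}\label{cor 1.5}
There is $\epsilon(n)>0$ such that the following hold for every closed manifold $(M^n,g)$.

{\rm (a)} If $\cO(g,1)\leq\epsilon(n)$, then $M$ has a metric with $|Rm|\leq1$ and volume at most $2\Vol(M,g)$. If also $\Vol(M,g)\leq\epsilon(n)$, then $M$ carries an $F$-structure of positive rank.

{\rm (b)} If $\cO\big(g,\lambda_1(g)^{-1/2}\big)\leq\epsilon(n)$, then $M$ is diffeomorphic to an infranilmanifold.
\end{cor}

The closest earlier result in the direction (ii) is due to Lee, Naber and Neumayer \cite{LNN}. They used the Ricci flow to find charts in which the metric is $L^p$-close to the Euclidean one, assuming that the scalar curvature and Perelman's entropy are almost nonnegative. Part (ii) needs neither assumption, and its bound is linear. In the direction (i) the closest results are \cite{Simon, KL, CL}, where $g_0$ is uniformly equivalent to a fixed background metric. Measuring a collapsed metric in immersed charts goes back to Petersen, Wei and Ye \cite{PWY}, who used H\"older and Sobolev norms. The model for the whole statement is the theorem of Koch and Tataru \cite{KT} on the Navier--Stokes equations.

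We stress that Theorem \ref{thm 1.3} concerns small constants. It does not describe the flows with $|Rm|\leq A/t$ and $A$ large, such as those of \cite{ST, BCW}. It also does not settle the existence conjecture for PIC1 metrics \cite[Conjecture 6.3]{Top}.

In section 2 we study a regular flow in a single chart. The point is that the Christoffel symbols are small when measured by the evolving metric. An affine change of coordinates therefore normalizes the flow at every smaller scale, although the metrics $g(t)$ are not uniformly equivalent.

In section 3 we prove two integral estimates. The first says that $g(0)$ is close to the Euclidean metric in every $L^m$, and it gives (ii). The second is an $L^2$ estimate for the heat equation which is uniform down to $t=0$.

Section 4 is the main step. We extend an almost isometry of $g(0)$ to a solution of the heat equation. By geometric rigidity \cite{FJM}, it stays an almost isometry outside a stopping region of small measure, and there it controls both the curvature and $\theta$. The use of a stopping region to prove a Carleson bound is borrowed from harmonic analysis, cf.\ \cite{FKP}. The outcome is that a regular flow is more regular than was assumed.

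In section 5 we compare the charts of Definition \ref{def 1.1} with the charts of the flow, which takes some care when $M$ is collapsed. This gives an existence time for metrics of bounded curvature that does not depend on the curvature bound. In section 6 we remove the curvature bound by exhaustion and prove the results above.

The letters $C$ and $c$ denote positive constants which depend only on $n$, unless we say otherwise. Norms of tensors are taken with respect to $g(t)$, and $dV_t$ is the volume element of $g(t)$.

\section{The Ricci flow in affine charts}

For a metric on an open subset of $\R^n$, the Christoffel symbols $\Gamma$ and their partial derivatives $\partial\Gamma$ transform as tensors under affine changes of coordinates. We measure them with $g(t)$.

\begin{definition}\label{def 2.1}
Let $\Omega\subset\R^n$ be open. A smooth Ricci flow on $\Omega\times[0,\tau]$ is \emph{$\kappa$-affine} if, for $t>0$,
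\begin{equation}\label{2.1}
t^{\frac12}|\Gamma|+t|\partial\Gamma|+t|Rm|+t^{\frac32}|\nabla Rm|\leq\kappa,
\end{equation}
and there is a smooth function $\vartheta$ on $\Omega\times(0,\tau]$ with
\begin{equation}\label{2.2}
0\leq\vartheta\leq\kappa^2,\qquad \Box\vartheta\geq Q:= t|Rc|^2+t^2|\nabla Rc|^2 .
\end{equation}
The flow is \emph{normalized} if $\tau=1$, $0\in\Omega$ and $g(0,1)=I$.
\end{definition}

This class is invariant under affine maps and parabolic rescaling. To \emph{normalize at $(y,s)$} means to pass to the coordinates $s^{-1/2}g(y,s)^{1/2}(z-y)$ and to the flow $s^{-1}g(st)$. When we do so, maps into $\R^n$ are multiplied by $s^{-1/2}$.

In sections 2--4 the number $\kappa$ is small, and whenever a radius $\rho\geq1$ occurs, $\rho^2\kappa$ is small.

\begin{lemma}\label{lem 2.2}
Let $g$ be $\kappa$-affine. For $0<s\leq t$,
\begin{equation}\label{2.3}
(s/t)^{C\kappa}g(t)\leq g(s)\leq(t/s)^{C\kappa}g(t).
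\end{equation}
If the segment from $y$ to $z$ lies in $\Omega$ and $|z-y|_{g(y,t)}\leq\rho\sqrt t$, then
\begin{equation}\label{2.4}
(1-C\rho\kappa)\,g(y,t)\leq g(z,t)\leq(1+C\rho\kappa)\,g(y,t).
\end{equation}
\end{lemma}

\pf
The first inequality follows from $|\partial_tg|\leq C\kappa/t$. For the second, note that $|\partial g|\leq2|\Gamma|\leq 2\kappa t^{-1/2}$. Let $a(\sigma)$ be the length of the vector $z-y$ at the point $y+\sigma(z-y)$. Then $|a'|\leq\kappa t^{-1/2}a^2$, so $a\leq2\rho\sqrt t$ on $[0,1]$. Now integrate the bound for $\partial g$ along the segment.
\qed

\begin{lemma}\label{lem 2.3}
There is $C_1=C_1(n)$ with the following property. Let $g(t)$ be a complete $\delta$-regular flow on $M\times[0,1]$, let $\rho\geq2$, and suppose that $\kappa=\rho^{C_1}\delta$ is small. For any $x\in M$, pull the flow back by the exponential map of $g(1)$ at $x$, using any orthonormal frame. The result is a normalized $\kappa$-affine flow on $B_\rho$, and $\vartheta$ is the pull-back of a function on $M$ satisfying (\ref{2.2}).
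\end{lemma}

\pf
Shi's estimates \cite{Shi} on the intervals $[\frac t2,t]$ give
\begin{equation}\label{2.5}
|\nabla^mRm|\leq C(m,n)\,\delta\, t^{-1-\frac m2}.
\end{equation}
Hence the exponential map is an immersion on $B_\rho$. The Jacobi equation and its first two derivatives give $|g-I|+|\partial g|+|\partial^2g|\leq\rho^C\delta$ on $B_\rho$ at $t=1$.

Along the flow $\partial_t\Gamma=g^{-1}*\nabla Rc$. So
\[
\big|\partial_t|\Gamma|\big|\leq C\delta t^{-1}|\Gamma|+C\delta t^{-\frac32}.
\]
Integrating backward from $t=1$ gives $t^{1/2}|\Gamma|\leq\rho^C\delta$. In the same way, $|\partial_t\partial\Gamma|\leq C|\nabla^2Rm|+C|\Gamma||\nabla Rm|\leq C\delta t^{-2}$ gives $t|\partial\Gamma|\leq\rho^C\delta$. This proves (\ref{2.1}).

The evolution equation of $Rc$ implies $\Box(t^2|Rc|^2)\leq-2t^2|\nabla Rc|^2+3t|Rc|^2$. Therefore $\vartheta=4\theta+n\delta^2-t^2|Rc|^2$ satisfies (\ref{2.2}).
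\qed

By a \emph{rigid motion} we mean a map $\ell(y)=Ay+a$ with $A\in SO(n)$.

\begin{lemma}\label{lem 2.4}
Let $g$ be a normalized $\kappa$-affine flow on a neighborhood of $\overline B_\rho$. There is a function $b$ on $\overline B_\rho\times[0,1]$ with
\[
e^{|y|}\leq b\leq Ce^{|y|},\qquad \Box b\geq0 .
\]
Let $u:\overline B_\rho\times[0,1]\to\R^n$ be continuous with $\Box u=0$ in the interior, and let $\ell$ be a rigid motion. Then
\begin{equation}\label{2.6}
|u-\ell|(y,t)\leq\sup_{B_\rho\times\{0\}}|u-\ell|+C\kappa+Ce^{|y|-\rho}\sup_{\partial B_\rho\times[0,1]}|u-\ell| .
\end{equation}
\end{lemma}

\pf
By Lemma \ref{lem 2.2}, the matrix $g^{-1}$ is at most $Ct^{-C\kappa}I$. Since $\Delta f=g^{ij}(\partial_i\partial_jf-\Gamma^k_{ij}\partial_kf)$, we get
\[
|\Delta\ell|\leq C\kappa t^{-\frac34},\qquad \big|\Delta e^{\sqrt{1+|y|^2}}\big|\leq Ct^{-\frac34}e^{\sqrt{1+|y|^2}} .
\]
So we may take $b=\exp\big(\sqrt{1+|y|^2}+Ct^{1/4}\big)$. For each unit vector $e$, apply the maximum principle to $\langle u-\ell,e\rangle-C\kappa t^{1/4}$, with a constant plus a multiple of $b$ as the barrier. This gives (\ref{2.6}).
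\qed

\section{Integral estimates up to the initial time}

Given $\vartheta$ as in (\ref{2.2}), we set $\psi=(1+\kappa^{-2}\vartheta)^{1/2}$. Since $\Box\psi^2=2\psi\Box\psi-2|\nabla\psi|^2$,
\begin{equation}\label{3.1}
1\leq\psi\leq\sqrt2,\qquad \frac{\Box\psi}{\psi}\geq\frac{Q}{4\kappa^2}+|\nabla\log\psi|^2 .
\end{equation}
Thus $\psi$ is a harmless weight which supplies a large multiple of $Q$. It is used in both estimates of this section.

\begin{prop}\label{prop 3.1}
Let $m\geq2$ and $\kappa\leq\kappa(m,n)$. If $g$ is a normalized $\kappa$-affine flow on $B_2$, then
\begin{equation}\label{3.2}
\Big(\int_{B_1}[g(t)]^m\,dy\Big)^{\frac1m}\leq C(m,n)\,\kappa,\qquad 0\leq t\leq1 .
\end{equation}
If it is defined on $B_{\rho+3}$, then
\begin{equation}\label{3.3}
\Big(\fint_{B_\rho}[g(t)]^m\,dy\Big)^{\frac1m}\leq C(m,n)\,\rho\kappa,\qquad 0\leq t\leq1 .
\end{equation}
\end{prop}

\pf
In this proof constants may depend on $m$, and all integrals are taken with respect to $dy$. Put $\sigma=A\kappa\leq1$, where $A=A(m,n)$ is large and will be fixed below. The constants $C$ and $C_2$ do not depend on $A$. Define
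\[
w=\tr g+\tr g^{-1}-2n\geq0,\qquad W=(\sigma^2+w)^m .
\]
We regard these as functions of the matrix $g$, and measure their derivatives with respect to $g$ by the metric $g$ itself. Diagonalizing $g$ gives $|w'|\leq(w^2+4w)^{1/2}$ and $|w''|\leq C(1+w)$. Hence
\begin{equation}\label{3.4}
|W'|\leq C\sigma^{-1}W,\qquad|W''|\leq C\sigma^{-2}W .
\end{equation}
In particular $|\partial_t\log W|\leq C/(At)$. By (\ref{2.4}), $w\leq C\kappa^2$ at $t=1$. So for large $A$,
\begin{equation}\label{3.5}
W\leq C\sigma^{2m}t^{-\frac14}\qquad\text{on }B_2\times(0,1].
\end{equation}

We have $\partial_tW=-2W'(Rc)$ and $R_{jk}=\partial_i\Gamma^i_{jk}-\partial_j\Gamma^i_{ik}+\Gamma*\Gamma$. Integrate by parts, and use (\ref{3.4}) and $|\partial g|\leq2|\Gamma|$. For compactly supported $\zeta\geq0$ this yields
\begin{equation}\label{3.6}
\Big|\int\zeta\,\partial_tW\Big|\leq C\int W\big(\sigma^{-2}|\Gamma|^2\zeta+\sigma^{-1}|\Gamma||\nabla\zeta|\big).
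\end{equation}
Fix a time-independent cut-off function $\phi\in C_0^\infty(B_2)$ with $0\leq\phi\leq1$, $\phi=1$ on $B_1$ and $|\partial\phi|^2\leq C\phi$. From $\Delta\psi=\partial_i(g^{ij}\partial_j\psi)+\Gamma^k_{ki}g^{ij}\partial_j\psi$ we get similarly
\begin{equation}\label{3.7}
\Big|\int W\phi\,\Delta\psi\Big|\leq C\int W|\nabla\psi|\big(\sigma^{-1}|\Gamma|\phi+|\nabla\phi|\big).
\end{equation}
By (\ref{3.1}), $\partial_t\psi\geq\Delta\psi+\frac{Q}{4\kappa^2}+\frac12|\nabla\psi|^2$. Combine this with (\ref{3.7}) and with (\ref{3.6}) for $\zeta=\psi\phi$. After absorbing $|\nabla\psi|$ by Young's inequality, we obtain
\begin{equation}\label{3.8}
\frac{d}{dt}\int\psi W\phi\geq\int W\Big(\frac{Q}{4\kappa^2}\phi-\frac{C_2}{\sigma^2}|\Gamma|^2\phi-C\frac{|\nabla\phi|^2}{\phi}\Big).
\end{equation}

To remove $|\Gamma|^2$ we use $|\partial_t\Gamma|\leq C|\nabla Rc|$. At each point, for large $A$,
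\begin{equation}\label{3.9}
\begin{split}
\partial_t\big(t|\Gamma|^2W\big)&\geq\Big(1-C\kappa-\frac CA\Big)|\Gamma|^2W-Ct|\Gamma||\nabla Rc|W\\
&\geq\frac12|\Gamma|^2W-CQW .
\end{split}
\end{equation}
Now define
\[
J(t)=\int\Big(\psi+\frac{2C_2}{\sigma^2}\,t|\Gamma|^2\Big)W\phi .
\]
By (\ref{3.8}) and (\ref{3.9}),
\[
J'\geq\Big(\frac1{4\kappa^2}-\frac{C}{A^2\kappa^2}\Big)\int QW\phi-C\int W\frac{|\nabla\phi|^2}{\phi}.
\]
Fix $A$ so that the first coefficient is positive. Since $|\nabla\phi|^2\leq Ct^{-C\kappa}\phi$, the bound (\ref{3.5}) gives $J'\geq-C\sigma^{2m}t^{-1/2}$. Also $J(1)\leq C\sigma^{2m}$. Hence
\[
\int_{B_1}w^m\leq J(t)\leq C\sigma^{2m}
\]
for $t>0$, and by continuity the outer inequality holds at $t=0$. As $[g]\leq C(\sqrt w+w)$, this proves (\ref{3.2}).

For (\ref{3.3}), normalize at $(z,1)$ for each $z\in B_\rho$. By (\ref{2.4}) the linear part of this change of coordinates is within $C\rho\kappa$ of $I$. Apply (\ref{3.2}) and cover $B_\rho$ by $C\rho^n$ of the resulting unit balls.
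\qed

\begin{lemma}\label{lem 3.2}
Consider a smooth Ricci flow for $0\leq t\leq1$ with $t|Rm|\leq\kappa$ and with a function $\vartheta$ satisfying (\ref{2.2}). Let $\beta$ solve $\Box\beta=0$, either on a closed manifold, or on a relatively compact smooth domain with zero boundary values. Then
\begin{equation}\label{3.10}
\int\beta^2\,dV_t\leq2\int\beta^2\,dV_0 .
\end{equation}
\end{lemma}

\pf
Let $\Psi=e^{-tR}\psi$. We have $\Box(tR)=R+2t|Rc|^2$, and (\ref{3.1}) gives $\Box\log\psi\geq\frac{Q}{4\kappa^2}+2|\nabla\log\psi|^2$. Therefore
\[
\frac{\Box\Psi}{\Psi}+R=\Box\log\Psi-|\nabla\log\Psi|^2+R\geq\frac{Q}{4\kappa^2}-2t|Rc|^2-2t^2|\nabla R|^2\geq0 .
\]
Next,
\[
\Box\frac{\beta^2}{\Psi}=-\frac{\beta^2}{\Psi^2}\Box\Psi-2\Psi\Big|\nabla\frac\beta\Psi\Big|^2 ,
\]
and $\beta^2/\Psi$ vanishes to second order on the boundary. Since $\partial_t\,dV_t=-R\,dV_t$,
\[
\frac d{dt}\int\frac{\beta^2}{\Psi}\,dV_t\leq-\int\frac{\beta^2}{\Psi^2}\big(\Box\Psi+R\Psi\big)\,dV_t\leq0 .
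\]
Finally $e^{-n\kappa}\leq\Psi\leq\sqrt2e^{n\kappa}$, and (\ref{3.10}) follows.
\qed

\section{Local curvature estimates}

Put $P=8n$. For a map $v$ from an oriented domain into $\R^n$, let $D_v$ be the distance from $dv$ to the orientation-preserving linear isometries, where the domain carries the metric $g(0)$. In coordinates,
\[
D_v=\dist\big(dv\;g(0)^{-1/2},\,SO(n)\big).
\]
This function is unchanged by normalization.

We recall the geometric rigidity theorem of Friesecke, James and M\"uller \cite{FJM}; see \cite{CS} for $q\neq2$. If $1<q<\infty$ and $v\in W^{1,q}(B_\rho,\R^n)$, then there is $A\in SO(n)$ with
\begin{equation}\label{4.1}
\|dv-A\|_{L^q(B_\rho)}\leq C(n,q)\,\|\dist(dv,SO(n))\|_{L^q(B_\rho)} .
\end{equation}

\begin{lemma}\label{lem 4.1}
Let $g$ be a normalized $\kappa$-affine flow on $B_{\rho+3}$. Let $v:B_\rho\to\R^n$ be smooth with $\int_{B_\rho}D_v^P\,dV_0\leq\kappa^P$. Then there is a rigid motion $\ell$ with $|v-\ell|\leq C\rho^2\kappa$ on $B_\rho$.
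\end{lemma}

\pf
Write $h=g(0)$. Then $\dist(dv,SO(n))\leq|h|^{1/2}D_v+[h]$. By H\"older's inequality and (\ref{3.3}),
\[
\int_{B_\rho}\big(|h|^{\frac12}D_v\big)^{4n}dy\leq\Big(\int_{B_\rho}D_v^P\,dV_0\Big)^{\frac12}\Big(\int_{B_\rho}\frac{|h|^{4n}}{\sqrt{\det h}}\,dy\Big)^{\frac12}\leq C\kappa^{4n}\rho^{\frac n2}.
\]
So the $L^{4n}$ average of $\dist(dv,SO(n))$ over $B_\rho$ is at most $C\rho\kappa$. Apply (\ref{4.1}) and Morrey's inequality.
\qed

\begin{prop}\label{prop 4.2}
Let $L\geq L_0(n)$ and $0<\eta\leq\kappa\leq\kappa_0(n,L)$. Let $g$ be a normalized $\kappa$-affine flow on $B_{20L}$. Let $\theta$ be continuous on $B_{20L}\times[0,1]$ and smooth for $t>0$, with
\[
\Box\theta=t|Rc|^2,\qquad\theta(\cdot,0)=0,\qquad0\leq\theta\leq\kappa^2 .
\]
Suppose there is a smooth map $v:\overline B_{4L}\to\R^n$ with $\int_{B_{4L}}D_v^P\,dV_0\leq\eta^P$. Then
\begin{equation}\label{4.2}
\theta(0,1)+|Rm|^2(0,1)\leq CL^{n+4}\eta^2+CL^4e^{-L}\kappa^2 .
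\end{equation}
\end{prop}

The constants $C$ here and below do not depend on $L$. We keep the hypotheses of the proposition for the rest of the section, and prepare its proof by three lemmas.

For $y\in\overline B_L$ and $0<s\leq1$ consider the ellipsoid
\[
\cE(y,s)=\{z:|z-y|_{g(y,s)}<L\sqrt s\},
\]
and let $\lambda\cE$ denote its dilation about $y$. By Lemma \ref{lem 2.2}, $\cE(y,s)\subset B_{3L}$ and $5\cE(y,s)\subset B_{11L}$. After normalizing at $(y,s)$ we therefore have a normalized $\kappa$-affine flow on $B_{5L}$, in which $\cE(y,s)$ is $B_L$. By (\ref{2.3}),
\begin{equation}\label{4.3}
\cE(y,s)\subset\cE(y,s')\quad\text{for }s\leq s',\qquad\cE(y,s)\subset\tfrac12\cE(y,16s)\quad\text{for }s\leq\tfrac1{16}.
\end{equation}
We call $\cE(y,s)$ \emph{bad} if
\[
\int_{\cE(y,s)}D_v^P\,dV_0>\kappa^Ps^{\frac n2}.
\]
We call the point $(y,s)$ \emph{good} if no $\cE(y,s')$ with $s\leq s'\leq1$ is bad. The point $(0,1)$ is good because $\eta\leq\kappa$. Let $\cB$ be the union of all bad ellipsoids; it is an open set.

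\begin{lemma}\label{lem 4.3}
$\Vol_{g(0)}(\cB)\leq CL^n(\eta/\kappa)^P$.
\end{lemma}

\pf
Suppose that $\cE(y,s)$ and $\cE(y',s')$ have a common point $z$, and that $s\leq2s'$. Compare $g(y,s)$ with $g(z,s)$, then with $g(z,s')$, and then with $g(y',s')$, using Lemma \ref{lem 2.2}. For every vector $\xi$ we get
\[
|\xi|_{g(y',s')}\leq1.01\,(2s'/s)^{\frac12}\,|\xi|_{g(y,s)} .
\]
So $\cE(y,s)$ has $g(y',s')$-diameter less than $3L\sqrt{s'}$, and $\cE(y,s)\subset4\cE(y',s')$.

The Vitali selection now gives disjoint bad ellipsoids $\cE_j=\cE(y_j,s_j)$ with $\cB\subset\bigcup4\cE_j$. By (\ref{3.3}), applied after normalizing at $(y_j,s_j)$, we have $\Vol_{g(0)}(4\cE_j)\leq CL^ns_j^{n/2}$. Since the $\cE_j$ are bad and disjoint, $\sum s_j^{n/2}\leq(\eta/\kappa)^P$.
\qed

Let $u=(u^1,\dots,u^n)$ solve $\Box u=0$ on $B_{4L}\times(0,1]$, with $u=v$ on the parabolic boundary. It is continuous on the closure and smooth on $B_{4L}\times[0,1]$. Define the matrix
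\[
E^{ab}=\langle\nabla u^a,\nabla u^b\rangle .
\]

\begin{lemma}\label{lem 4.4}
At every good point, $|E-I|^2+t|\nabla^2u|^2\leq CL^4\kappa^2$.
\end{lemma}

\pf
Put
\[
\omega(y,s)=s^{-\frac12}\sup\big\{|u(z,t)-v(z)|:z\in\cE(y,s),\ 0\leq t\leq s\big\}.
\]
We first show that $\omega(y,s)\leq CL^2\kappa$ if $(y,s)$ is good. Lemma \ref{lem 4.1} and (\ref{2.6}) on $B_{4L}$ give $|u-v|\leq CL^2\kappa$ everywhere. This settles the case $s\geq\frac1{16}$.

If $s<\frac1{16}$, then $(y,16s)$ is also good, and we normalize there. Lemma \ref{lem 4.1} gives a rigid motion $\ell$ with $|v-\ell|\leq CL^2\kappa$ on $B_L$. By (\ref{2.6}), on $B_{L/2}\times[0,1]$,
\[
|u-v|\leq CL^2\kappa+Ce^{-\frac L2}\omega(y,16s).
\]
In view of (\ref{4.3}), for $L\geq L_0$ this implies
\[
\omega(y,s)\leq CL^2\kappa+\tfrac12\,\omega(y,16s).
\]
The bound on $\omega$ follows by iteration.

Now normalize at the good point $(y,s)$ itself. By Lemma \ref{lem 4.1} and the bound on $\omega$, there is a rigid motion $\ell$ with $|u-\ell|\leq CL^2\kappa$ on $B_L\times[0,1]$. Consider the cylinder $B_1\times[\frac12,1]$. There, by (\ref{2.1}), the operator $\Box$ is uniformly parabolic with uniformly Lipschitz coefficients, and the function $\Box(u-\ell)=\Delta\ell$ has Lipschitz norm at most $C\kappa$. The interior Schauder estimate gives
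\[
|\partial u-\partial\ell|+|\partial^2u|\leq CL^2\kappa\qquad\text{at }(0,1).
\]
At this point $g=I$ and $|\Gamma|\leq\kappa$, so the lemma follows.
\qed

\begin{lemma}\label{lem 4.5}
There are positive constants $c_1(n)$ and $c_2(n)$ such that the function
\[
Z=|E-I|^2+c_1t|\nabla^2u|^2+c_2\big(\theta+t^2|Rm|^2\big)
\]
satisfies $\Box Z\leq0$ at every good point.
\end{lemma}

\pf
By Lemma \ref{lem 4.4}, $|E-I|$ is as small as we like at good points, once $\kappa_0$ is small. So $\nabla u^1,\dots,\nabla u^n$ is an almost orthonormal frame there. The identity
\[
2\nabla^2u^a(\nabla u^b,\nabla u^c)=\langle\nabla E^{ac},\nabla u^b\rangle+\langle\nabla E^{ab},\nabla u^c\rangle-\langle\nabla E^{bc},\nabla u^a\rangle
\]
and the Ricci identity for $\nabla^3u$ then give
\begin{equation}\label{4.4}
|\nabla^2u|\leq C|\nabla E|,\qquad|Rm|\leq C|\nabla^3u| .
\end{equation}

Along the Ricci flow, Bochner's formula reads $\Box E^{ab}=-2\langle\nabla^2u^a,\nabla^2u^b\rangle$. Hence
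\[
\Box|E-I|^2\leq-2|\nabla E|^2+4|E-I||\nabla^2u|^2\leq-c|\nabla^2u|^2 .
\]
The Hessians $\nabla^2u^a$ solve the Lichnerowicz heat equation, so
\[
\Box\big(t|\nabla^2u|^2\big)\leq(1+C\kappa)|\nabla^2u|^2-2t|\nabla^3u|^2\leq2|\nabla^2u|^2-ct|Rm|^2 .
\]
Finally $\Box(\theta+t^2|Rm|^2)\leq Ct|Rm|^2$. Choose first $c_1$ and then $c_2$ small.
\qed

\medskip
\noindent{\it \textbf{Proof of Proposition \ref{prop 4.2}}:}~
By Lemma \ref{lem 4.4} there is $\mu=CL^4\kappa^2\leq1$ such that $Z\leq\mu/2$ at good points. On $B_{4L}$ define
\[
\beta_0=2\mu\,1_{\cB}+\min\big\{\mu,\,|E(\cdot,0)-I|^2\big\}.
\]
This function is bounded and lower semicontinuous, so it is an increasing limit of nonnegative functions in $C_0^\infty(B_{4L})$. Solve the heat equation with these initial values and zero boundary values, and let $\beta\geq0$ be the limit. Then $\beta$ is a smooth solution for $t>0$, and $\liminf\beta(z,t)\geq\beta_0(y)$ as $(z,t)\to(y,0)$.

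\smallskip
\emph{Step 1: $\beta(0,1)\leq CL^{n+4}\eta^2$.} Since $|E(\cdot,0)-I|\leq2D_v+D_v^2$, the second term of $\beta_0$ is at most $9D_v^2$. Also $\Vol_{g(0)}(B_{4L})\leq CL^n$ by (\ref{3.3}). So Lemma \ref{lem 4.3} and H\"older's inequality give
\[
\|\beta_0\|_{L^2(dV_0)}\leq C\mu L^{\frac n2}(\eta/\kappa)^{\frac P2}+CL^{\frac n2}\eta^2\leq CL^{n+4}\eta^2 .
\]
By Lemma \ref{lem 3.2}, the same bound holds for $\|\beta\|_{L^2(dV_t)}$. Now use the local $L^2$--$L^\infty$ estimate on $B_1\times[\frac12,1]$.

\smallskip
\emph{Step 2: if $(y,s)\in\overline B_L\times(0,1]$ is not good, then $\beta(y,s)\geq\mu$.} By (\ref{4.3}), $\cE(y,s)$ lies in a bad ellipsoid, so $\beta_0\geq2\mu$ on it. Normalize at $(y,s)$, and compare $2\mu-\beta$ with $2\mu e^{-L/2}b$ on $\overline B_{L/2}\times(0,1]$, where $b$ is from Lemma \ref{lem 2.4}. We get $2\mu-\beta(y,s)\leq C\mu e^{-L/2}\leq\mu$.

\smallskip
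\emph{Step 3.} Return to the original coordinates. For $\sigma>0$ consider
\[
G=\min\{Z,\mu\}-\beta-\mu e^{-L}b-\sigma t\qquad\text{on }\overline B_L\times(0,1].
\]
We have $G\leq0$ on $\partial B_L\times(0,1]$. Since $Z$ extends continuously to $t=0$ with value $|E(\cdot,0)-I|^2$, we also have $\limsup G\leq0$ as $t\to0$.

If $G$ were positive somewhere, it would have a positive maximum at a point $(y,s)$ with $y\in B_L$ and $s>0$. There $\beta<\mu$, so $(y,s)$ is good by Step 2. Then $\min\{Z,\mu\}=Z$ near $(y,s)$, and Lemma \ref{lem 4.5} gives $\Box G\leq-\sigma<0$ at $(y,s)$. This is impossible at a maximum.

Hence $G\leq0$. Let $\sigma\to0$ and evaluate at the good point $(0,1)$:
\[
Z(0,1)\leq\beta(0,1)+C\mu e^{-L}.
\]
Together with Step 1 this is (\ref{4.2}).
\qed

\section{Existence time estimates}

To apply Proposition \ref{prop 4.2} we need the map $v$. It will be the transition map from an exponential chart of the flow to a chart as in Definition \ref{def 1.1}. Neither chart is injective. So we must show that the transition map exists on a large ball, and bound its multiplicity.

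\begin{lemma}\label{lem 5.1}
There is $\Lambda=\Lambda(n)$ with the following property. Let $L\geq1$ and $r=\Lambda L$. Let $g(t)$ be a complete $\delta$-regular flow on $M\times[0,1]$ with $\delta\leq\delta(n,L)$. Let $\Phi:B_r\to M$ be an immersion with $\Phi(0)=x$ and
\[
\Big(\fint_{B_r}[\Phi^*g(0)]^{10n}dy\Big)^{\frac1{10n}}\leq\epsilon\leq\frac1r .
\]
Then, in a suitable exponential chart of $g(1)$ at $x$, there is a smooth map $v:\overline B_{4L}\to\R^n$ with $\int_{B_{4L}}D_v^P\,dV_0\leq C(n,L)\,\epsilon^P$.
\end{lemma}

\pf
Let $U$ be the ball $B_r$ equipped with the flow $\Phi^*g(t)$, and let $\iota:U\to\R^n$ be the inclusion. Write $h=\Phi^*g(0)$. In this proof $C$ and $c$ depend on neither $\Lambda$ nor $L$. Since $D_\iota\leq[h]$, H\"older's inequality gives
\begin{equation}\label{5.1}
\int_UD_\iota^P\,dV_0\leq C\epsilon^Pr^n .
\end{equation}
Let $f$ be Lipschitz with compact support in $U$. Apply Morrey's inequality with exponent $\frac{3n}2$, and then H\"older's inequality, using $\fint|h|^{3n}(\det h)^{-3/2}dy\leq C$. We get
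\begin{equation}\label{5.2}
\sup|f|^{2n}\leq Cr^n\int_U|\nabla f|_{g(0)}^{2n}\,dV_0 .
\end{equation}

Below, geodesics, exponential maps and the balls $B(z,\rho)\subset U$ refer to $g(1)$. For $z\in U$ let $a(z)$ be the supremum of the radii of balls on which $\exp_z$ is defined. By the Hopf--Rinow argument, if $\rho<a(z)$ then $B(z,\rho)=\exp_z(B_\rho)$, and this set is relatively compact in $U$. The map $\Phi\circ\exp_z$ is an exponential map of $M$. So by Lemma \ref{lem 2.3}, for $\rho\leq\min\{a(z),20L\}$ the map $\exp_z$ is an immersion on $B_\rho$, and $\exp_z^*g(1)$ is within a factor $2$ of $I$.

Let $H\geq1$ be the least function with $H^{-1}g(1)\leq g(0)\leq Hg(1)$. By Lemma \ref{lem 2.3} and Proposition \ref{prop 3.1},
\begin{equation}\label{5.3}
\int_{B_\rho}(H\circ\exp_z)^{5n}\,dy\leq C\qquad\text{if }\rho\leq\min\{1,a(z)\}.
\end{equation}

\smallskip
\emph{Step 1: multiplicity.} Suppose $3\rho<a(z)$ and $\rho\leq5L$. Let $N(z,\rho)$ be the largest number of preimages of a point under $\exp_z|_{B_\rho}$, and let $V(z,\rho)=\Vol_{g(1)}B(z,\rho)$. We count preimages as in \cite{CGT}. Any two points of $B(z,\rho)$ are joined by a path of length less than $2\rho$. By the Gauss lemma its lifts starting in $B_\rho$ stay in $B_{3\rho}$, and distinct lifts have distinct endpoints. So every point of $B(z,\rho)$ has at least $N(z,\rho)$ preimages in $B_{3\rho}$, and
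\begin{equation}\label{5.4}
N(z,\rho)\,V(z,\rho)\leq C\rho^n .
\end{equation}
If also $\rho\leq1$, apply (\ref{5.2}) to $f=(\rho-d_{g(1)}(z,\cdot))_+$. By the Cauchy--Schwarz inequality and (\ref{5.3}),
\[
\rho^{2n}\leq Cr^n\int_{B(z,\rho)}H^{\frac{3n}2}\,dV_1\leq Cr^nV(z,\rho)^{\frac12}.
\]
Thus, for $\rho\leq1$,
\begin{equation}\label{5.5}
V(z,\rho)\geq c\,r^{-2n}\rho^{4n},\qquad N(z,\rho)\leq Cr^{2n}\rho^{-3n}.
\end{equation}

\smallskip
\emph{Step 2: oscillation of $\iota$.} Let $\rho\leq1$ and $3\rho<a(z)$. The Euclidean differential of $\iota\circ\exp_z$ is bounded by $C\big((1+D_\iota)H^{1/2}\big)\circ\exp_z$. By H\"older's inequality, (\ref{5.3}), (\ref{5.1}) and (\ref{5.5}),
\[
\|d(\iota\circ\exp_z)\|_{L^{4n}(B_\rho)}\leq C+C\big(N(z,\rho)\,\epsilon^Pr^n\big)^{\frac1P}\leq C+C\epsilon\,r^{\frac38}\rho^{-\frac38}\leq C\rho^{-\frac38}.
\]
Morrey's inequality multiplies this by $\rho^{3/4}$. Hence
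\begin{equation}\label{5.6}
|\iota-\iota(z)|\leq C\rho^{\frac38}\qquad\text{on }B(z,\rho).
\end{equation}

\smallskip
\emph{Step 3: $a(0)>20L$.} Suppose that $a=a(0)\leq20L$. Then some unit speed geodesic $\gamma:[0,a)\to U$ from $0$ leaves every compact subset of $U$. Moreover $a(\gamma(\sigma))\geq a-\sigma$. Move along $\gamma$ in steps of length $\min\{1,(a-\sigma)/4\}$, where $\sigma$ is the current parameter. There are at most $20L$ steps of length $1$, and the remaining lengths decrease geometrically. Summing (\ref{5.6}), we get $|\iota\circ\gamma|\leq C_3L$ with $C_3=C_3(n)$. Take $\Lambda=2C_3$. Then $\gamma$ stays in $\overline B_{r/2}$, a contradiction.

\smallskip
Choose the frame so that $\exp_0$ preserves orientation, and put $v=\iota\circ\exp_0$. Then $D_v=D_\iota\circ\exp_0$. By (\ref{5.4}) and (\ref{5.5}),
\[
N(0,5L)\leq CL^n/V(0,1)\leq C(n,L).
\]
The lemma now follows from (\ref{5.1}).
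\qed

\begin{prop}\label{prop 5.2}
There are positive constants $A$, $\tau\leq1$ and $\epsilon_1$, depending only on $n$, with the following property. Let $g(t)$ be a complete Ricci flow with bounded curvature on $M\times[0,T]$. Suppose $T\leq\tau r_0^2$ and $\cO(g(0),r_0)\leq\epsilon\leq\epsilon_1$. Let $\theta$ be the bounded solution of $\Box\theta=t|Rc|^2$ with $\theta(\cdot,0)=0$. If
\begin{equation}\label{5.7}
\theta+t^2|Rm|^2\leq(A\epsilon)^2\qquad\text{on }M\times[0,T],
\end{equation}
then in fact $\theta+t^2|Rm|^2\leq\frac14(A\epsilon)^2$ on $M\times[0,T]$.
\end{prop}

\pf
Put $\delta=A\epsilon$, $\kappa=(20L)^{C_1}\delta$ and $\tau=\min\{1,(\Lambda L)^{-2}\}$, where $L$ and $A$ will be chosen below. By (\ref{5.7}) the flow is $\delta$-regular.

Fix $(x,t)$ with $t>0$ and rescale so that $t=1$; then $r_0\geq\Lambda L$. By Lemma \ref{lem 2.3}, the exponential chart at $x$ is a normalized $\kappa$-affine flow on $B_{20L}$. Lemma \ref{lem 5.1}, applied with $2\epsilon$ in place of $\epsilon$, provides the map $v$ of Proposition \ref{prop 4.2} with $\eta=C_4\epsilon$, where $C_4=C_4(n,L)$. If $A\geq C_4$ then $\eta\leq\kappa$, and (\ref{4.2}) gives
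\[
\theta(x,1)+|Rm|^2(x,1)\leq CL^{n+4}C_4^2\,\epsilon^2+CL^{4+2C_1}e^{-L}\delta^2 .
\]
First choose $L\geq L_0$ so that the second term is at most $\delta^2/8$. Then choose $A\geq C_4$ so that the first term is at most $\delta^2/8$. Finally choose $\epsilon_1$ so that the smallness assumptions of the results just quoted hold.
\qed

\begin{theorem}\label{thm 5.3}
Let $(M,g_0)$ be complete with bounded curvature and $\cO(g_0,r_0)\leq\epsilon\leq\epsilon_2(n)$. Then (\ref{1.1}) has a complete solution with bounded curvature on $[0,r_0^2]$. The function $\theta$ of Proposition \ref{prop 5.2} satisfies $\theta+t^2|Rm|^2\leq C\epsilon^2$.
\end{theorem}

\pf
By \cite{Shi}, there is a complete solution for a short time, and it continues as long as its curvature stays bounded. For $F(t)=\sup_M|Rm|$, the maximum principle gives $F'\leq CF^2$ and $(\sup_M\theta)'\leq ntF^2$, in the sense of forward difference quotients.

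Hence (\ref{5.7}) holds for a short time. If it holds on $[0,T)$ with $T\leq\tau r_0^2$, then by Proposition \ref{prop 5.2} it holds there with the factor $\frac14$. So the flow extends past $T$, and (\ref{5.7}) continues to hold slightly beyond $T$. It follows that (\ref{5.7}) holds on $[0,\tau r_0^2]$.

In particular $F(\tau r_0^2)\leq A\epsilon/(\tau r_0^2)$. If $\epsilon_2$ is small, the inequality $F'\leq CF^2$ shows that $F\leq2A\epsilon/(\tau r_0^2)$ on $[\tau r_0^2,r_0^2]$. On this interval $\theta$ increases by at most $C\epsilon^2$.
\qed

\section{Short-time existence of the Ricci flow}

We now remove the curvature bound. We approximate $g_0$ by complete conformal metrics on an exhaustion, a device used by Topping \cite{Top10} and Hochard \cite{Hoc}. We also need two results of Chen \cite[Corollaries 2.3 and 3.2]{Chen} about complete Ricci flows:
\begin{enumerate}
\item[(C1)] A lower bound $R\geq-K$, with $K\geq 0$, is preserved.
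\item[(C2)] If $|Rm|\leq a/t$, and if $|Rm|\leq\rho^{-2}$ on the ball of radius $\rho$ about $x$ at $t=0$, then $|Rm|(x,t)\leq C(a,n)\rho^{-2}$.
\end{enumerate}

\medskip
\noindent{\it \textbf{Proof of Theorem \ref{thm 1.3}}:}~
(i) By Theorem \ref{thm 5.3} we may assume that $M$ is noncompact. Fix $o\in M$ and a smooth proper function $f\geq0$ with $|\nabla f|\leq2$. Fix a smooth function $\chi:\R\to[0,1]$ with $|\chi'|\leq2$, such that $\chi=1$ on $(-\infty,1]$ and $\chi>0$ exactly on $(-\infty,2)$. For large $k$ put
\[
w_k=\chi(f/k),\qquad g_k=w_k^{-2}g_0 ,
\]
on the component $M_k$ of $\{w_k>0\}$ containing $o$. The metric $g_k$ is complete, because $w_k$ is Lipschitz and vanishes on $\partial M_k$. It has bounded curvature, because $w_k$ is smooth on the compact set $\overline M_k$. On any given compact set, $g_k=g_0$ for large $k$.

We claim that $\cO(g_k,r_0)\leq5\epsilon$ for large $k$. Let $x\in M_k$, $r\leq r_0$ and $a=w_k(x)$. Choose an immersion $\Phi:B_{ar}\to M$ with $\Phi(0)=x$ for which the mean in Definition \ref{def 1.1} is at most $2\epsilon$. By Morrey's inequality for the function $d_{g_0}(x,\Phi(\cdot))$, the image of $\Phi$ lies within distance $Car$ of $x$. On this image $|w_k/a-1|\leq Cr_0/k$, so it lies in $M_k$. The immersion $y\mapsto\Phi(ay)$ of $B_r$ pulls $g_k$ back to the matrix $(a/w_k)^2\,\Phi^*g_0$, evaluated at $ay$. This proves the claim.

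Theorem \ref{thm 5.3} gives complete flows $g_k(t)$ on $M_k\times[0,r_0^2]$, together with functions $\theta_k\geq0$, such that
\[
\Box\theta_k=t|Rc|^2,\qquad\theta_k+t^2|Rm|^2\leq C\epsilon^2 .
\]
By (C2), their curvatures are bounded on compact subsets of $M\times[0,r_0^2]$, uniformly in $k$. The local derivative estimates up to $t=0$ \cite[Theorem 14.16]{RFII} then bound all derivatives. So a subsequence converges smoothly on compact sets to a solution $g(t)$ of (\ref{1.1}) on $M\times[0,r_0^2]$. By interior estimates, a subsequence of $\theta_k$ converges smoothly for $t>0$. Hence $g(t)$ is $C\epsilon$-regular.

The distance distortion estimate \cite[Lemma 8.3]{P} and $g_k\geq g_0$ give $d_{g_k(t)}\geq d_{g_0}-C\sqrt t$. Passing to the limit in the length of each fixed path, we get $d_{g(t)}\geq d_{g_0}-C\sqrt t$. So $g(t)$ is complete. The estimate (\ref{1.3}) is (\ref{2.5}).

(ii) Let $x\in M$ and $r\leq r_0$, and rescale so that $r=1$. By Lemma \ref{lem 2.3}, the exponential chart of $g(1)$ at $x$ is a normalized $C\epsilon$-affine flow on $B_2$. Take $\Phi=\exp_x|_{B_1}$, and apply (\ref{3.2}) with $m=10n$ and $t=0$.
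\qed

\begin{remark}\label{rem 6.1}
Lee \cite{Lee} proved that on a noncompact manifold, two complete Ricci flows with the same smooth initial metric and with $|Rm|\leq a/t$ coincide. So the solution in (i) does not depend on $r_0$ or on the exhaustion. If $\cO(g_0,r)\leq\epsilon_0$ for every $r$, it exists for all time.
\end{remark}

\begin{remark}\label{rem 6.2}
We have not tried to optimize the exponent $10n$. By (i) and Proposition \ref{prop 3.1}, it can be replaced in Theorem \ref{thm 1.3} by any larger exponent $m$, with constants depending on $m$.
\end{remark}

\noindent{\it \textbf{Proof of Corollary \ref{cor 1.4}}:}~
By (C1), $R\geq-K$ along the flow. Put $\theta=\frac t2(R+K)$. Then
\[
0\leq\theta\leq\tfrac12(n\delta+Kr_0^2),\qquad\Box\theta=\tfrac12(R+K)+t|Rc|^2\geq t|Rc|^2 .
\]
So the flow is $C\sqrt{\delta+Kr_0^2}$-regular, and Theorem \ref{thm 1.3}(ii) gives the estimate. Letting $r_0\to0$ proves the ``only if'' part of the last assertion. For the ``if'' part, apply Theorem \ref{thm 1.3}(i) at all small scales. The resulting flows coincide by Remark \ref{rem 6.1}, or by \cite{H82} if $M$ is closed.
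\qed

\medskip
\noindent{\it \textbf{Proof of Corollary \ref{cor 1.5}}:}~
In (b), rescale so that $\lambda_1(g)=1$. In both cases Theorem \ref{thm 1.3} gives a $C\epsilon$-regular flow on $[0,1]$ starting from $g$, where $\epsilon=\epsilon(n)$.

(a) Lemma \ref{lem 3.2} with $\beta\equiv1$ gives $\Vol(M,g(1))\leq2\Vol(M,g)$, and $|Rm(g(1))|\leq C\epsilon\leq1$. By Cheeger and Gromov \cite{CG}, a closed manifold with $|Rm|\leq1$ and sufficiently small volume carries an $F$-structure of positive rank.

(b) Let $\rho=\rho(n)$ be large, and let $\epsilon$ be small in terms of $\rho$. Let $\mathsf B$ be a $g(1)$-ball of radius $\rho$ with center $x$, and let $H$ be as in the proof of Lemma \ref{lem 5.1}. Let $N$ be the maximal multiplicity of $\exp_x$ on $B_\rho$. Then $N\Vol_{g(1)}(\mathsf B)\geq c\rho^n$. As in Step 1 of that proof, every point of $\mathsf B$ has at least $N$ preimages in $B_{3\rho}$. So Lemma \ref{lem 2.3} and (\ref{3.3}) give
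\[
\int_{\mathsf B}H^{2n}\,dV_1\leq\frac{C\rho^n}{N}\leq C\Vol_{g(1)}(\mathsf B).
\]
Put $f=(1-d_{g(1)}(x,\cdot)/\rho)_+$. By this bound, the Cauchy--Schwarz inequality and the Bishop--Gromov inequality for $g(1)$,
\[
\int|\nabla f|^2_{g}\,dV_0\leq C\rho^{-2}\Vol_{g(1)}(\mathsf B),\qquad\int f^2\,dV_0\geq c\Vol_{g(1)}(\mathsf B).
\]
If $g(1)$ had diameter greater than $2\rho$, two such functions with disjoint supports would give $\lambda_1(g)\leq C\rho^{-2}<1$. Hence the diameter of $g(1)$ is at most $2\rho$, and
\[
\sup_M|Rm(g(1))|\cdot\operatorname{diam}(M,g(1))^2\leq C\rho^2\epsilon .
\]
By the theorem of Gromov and Ruh \cite{G, Ruh}, a closed manifold for which this product is sufficiently small is diffeomorphic to an infranilmanifold.
\qed

\end{document}
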